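# Lifetime and chirality reversal of magnetic solitons: Weak-damping solution of the Landau-Lifshitz-Gilbert equation for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Landau-Lifshitz-Gilbert (LLG) equation of an isotropic nanowire has exact chiral solitons when damping is neglected. Here we determine its evolution on the damping time scale $1/\alpha$, as the Gilbert constant $\alpha$ tends to zero. Both spin-transfer torques are kept, the current may vary in time, and the initial state may contain any number of solitons together with spin waves of any size. Under two nondegeneracy conditions we prove that each soliton obeys one explicit differential equation, that the spin-wave spectrum evolves linearly, and that no new soliton is created. The soliton lifetime and range follow in closed form. No current protocol can sustain a soliton, but a current above an explicit threshold reverses its chirality.

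*Introduction.—* The undamped isotropic ferromagnet is equivalent to the focusing nonlinear Schrödinger (NLS) equation [1], and its solitons are known exactly [2]. Jin *et al.* [3] included the adiabatic spin-transfer torque in this mapping and classified the solitons by chirality. Their exact results require $\alpha=0$. They studied the soliton lifetime, and an anti-damping effect of the non-adiabatic torque, by simulation.

Analytical work on damping has relied on formal perturbation theory. This gives adiabatic equations for a single soliton [4–6], or equations for the scattering data that close once radiation is dropped or expanded [7,8]. Recent nanowire studies examine damping numerically [9]. We know of no proof that the LLG equation follows such a reduced description, in particular in the presence of other solitons and strong radiation.

In this Letter we prove such a description for large initial data. The main tools are a formula for time averages along arbitrary NLS solutions, and an estimate that prevents solitons from emerging out of the continuous spectrum. Full proofs are in the Supplementary Materials.

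*Modeling.—* We use the exchange-only model of Ref. [3] and keep both Zhang-Li torques [10]:

$$\mathbf m_t+u\mathbf m_x=-\mathbf m\times\mathbf m_{xx}+\mathbf m\times(\alpha\mathbf m_t+\beta u\mathbf m_x),\qquad|\mathbf m|=1. \tag{1}$$

Here $u$ is proportional to the current and $\beta$ is the non-adiabatic coefficient. In the frame moving with velocity $(1+\alpha\beta)u/(1+\alpha^2)$, with $t/(1+\alpha^2)$ as the new time, this reads

$$\mathbf m_t=-\mathbf m\times\mathbf m_{xx}+\alpha\left(\mathbf m_{xx}+|\mathbf m_x|^2\mathbf m+w\,\mathbf m\times\mathbf m_x\right),\qquad w=(\beta/\alpha-1)u. \tag{2}$$

We let $w$ be any fixed bounded, piecewise continuous function of the slow time $s=\alpha t\ge0$. The initial state is fixed, with $\mathbf m_0-\mathbf e_z$ and all its derivatives square integrable.

Writing $\mathbf m_x$ as a complex field $q$ in a parallel frame maps Eq. (2) exactly to

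$$q_t=iq_{xx}+\tfrac i2|q|^2q+\alpha F,\qquad F=q_{xx}-iwq_x+iq\int_{-\infty}^x\left(\operatorname{Im}\bar qq_x-w|q|^2\right)dx'. \tag{3}$$

For $w=0$ this mapping is due to Ref. [4].

For $\lambda=k+i\eta$ with $\eta>0$, consider the Zakharov-Shabat problem

$$\partial_xf_1=\tfrac12\bar qf_2,\qquad\partial_xf_2=i\lambda f_2-\tfrac12qf_1,\qquad f(-\infty)=(1,0). \tag{4}$$

The coefficient $a(\lambda)=f_1(+\infty)$ is conserved when $\alpha=0$. It factorizes as

$$a(\lambda)=\prod_jb_j(\lambda)\,\exp\left[\frac i4\int\frac{d\mu(\xi)}{\xi-\lambda}\right],\qquad b_j=\frac{\lambda-\lambda_j}{\lambda-\bar\lambda_j}. \tag{5}$$

The zeros $\lambda_j=k_j+i\eta_j$ describe solitons. The finite positive measure $\mu$ is the spin-wave spectrum.

*Chiral solitons under weak damping.—* A single zero $\lambda$ corresponds to $q=2\eta\operatorname{sech}(\eta x)e^{ikx}$, up to phase and translation. Its magnetization $\mathbf m_{\lambda,\theta}$ is

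$$m^x-im^y=\frac{2\eta}{|\lambda|^2}(\eta\tanh\eta x-ik)\operatorname{sech}(\eta x)\,e^{i(kx+\theta)},\qquad m^z=1-\frac{2\eta^2}{|\lambda|^2}\operatorname{sech}^2\eta x. \tag{6}$$

This is the profile of Ref. [3], with $\eta$ and $k$ equal to twice the parameters used there. It has chirality $\operatorname{sgn}k$, velocity $2k$ and energy $4\eta$.

Starting from the scattering data of $\mathbf m_0$, define

$$\frac{d\lambda_j}{ds}=-2\eta_j\lambda_j\left[\frac{\eta_j}3+i(k_j-w)\right],\qquad y_j(s)=2\int_0^sk_j\,ds', \tag{7}$$

$$d\mu_s(\xi)=\exp\left[-2\int_0^s(\xi^2-w\xi)\,ds'\right]d\mu_0(\xi). \tag{8}$$

Fix any $S>0$ and assume the following.

**(H1)** Initially $a$ has $N\ge0$ zeros, all simple, and $\mu_0$ has a bounded density.

**(H2)** No two world lines are tangent: $(y_i,k_i)\ne(y_j,k_j)$ on $[0,S]$ for $i\ne j$.

Condition (H1) holds in the usual generic case, where $q$ is integrable and $a$ has no real or multiple zeros. It also holds for all multi-solitons with distinct eigenvalues. Condition (H2) allows collisions at unequal velocities and is empty for $N\le1$. Nothing is assumed small except $\alpha$.

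**Theorem.** *Under (H1) and (H2), the following hold as $\alpha\to0$.*

*(i) At time $t=s/\alpha$, the function $a(\lambda)$ converges to the expression (5) built from $\lambda_1(s),\dots,\lambda_N(s)$ and $\mu_s$. The convergence is uniform for $0\le s\le S$ and $\operatorname{Im}\lambda\ge\delta$, for every $\delta>0$. The energy $\frac12\int|\mathbf m_x|^2dx$ converges to $4\sum_j\eta_j(s)+\frac12\mu_s(\mathbb R)$.*

*(ii) Let $\varepsilon>0$. For all $t\le S/\alpha$ outside a set of length $o(1/\alpha)$, there are phases $\theta_j$ and positions $x_j$ with $|\alpha x_j-y_j(\alpha t)|<\varepsilon$ such that*

$$\sup_x\Big|\mathbf m(x,t)-\mathbf e_z-\sum_{j=1}^N\big[\mathbf m_{\lambda_j(\alpha t),\theta_j}(x-x_j)-\mathbf e_z\big]\Big|<\varepsilon.$$

For one soliton, Eq. (7) is the law that formal adiabatic theory predicts. The theorem shows that it governs every soliton of a large state, through collisions and in the presence of radiation that the current may amplify.

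*Spin-current coupling and damping law.—* In real form, with primes denoting $d/ds$, Eq. (7) is

$$k'=\tfrac43\eta^2\left(k-\tfrac32w\right),\qquad\eta'=2\eta\left[k(w-k)-\tfrac13\eta^2\right]. \tag{9}$$

We draw three consequences, writing $\lambda_0=k_0+i\eta_0$ for the initial value.

First, a soliton gains energy exactly when $k(w-k)>\eta^2/3$, so a given current can amplify only one chirality. The current drops out of

$$(|\lambda|^2)'=-\tfrac43\eta^2|\lambda|^2. \tag{10}$$

Hence $\int_0^\infty\eta^4ds\le\frac34|\lambda_0|^2$ for every protocol $w(s)$. Since $\eta'$ is bounded, $\eta\to0$. At weak damping, the anti-damping effect seen in Ref. [3] can therefore only be transient.

Second, for constant $w$, Eqs. (9) and (10) give the first integral

$$I=\left(k-\tfrac32w\right)|\lambda|^2,\qquad k'=\tfrac43\left[I+k^2\left(\tfrac32w-k\right)\right], \tag{11}$$

so the motion reduces to an elementary quadrature. A soliton with $k_0>0$ reverses its chirality if and only if

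$$w>w_c=2|\lambda_0|\sin\left(\frac13\arcsin\frac{k_0}{|\lambda_0|}\right). \tag{12}$$

Indeed, $k$ decreases only if $w>2k_0/3$. It then passes through zero exactly when $k^2(\frac32w-k)<-I$ on all of $[0,k_0]$. This is automatic for $w\ge k_0$. For $w<k_0$ the maximum lies at $k=w$, and the condition becomes $w^3<(3w-2k_0)|\lambda_0|^2$. The triple-angle formula turns this into Eq. (12). At the moment of reversal, the core of the profile (6) points along $-\mathbf e_z$. The case $k_0<0$ follows from $(k,w)\to(-k,-w)$.

Third, let $w=0$ and $k_0>0$, and put $k_\infty=(k_0|\lambda_0|^2)^{1/3}$. The polarization used in Ref. [3] to define the lifetime is

$$\tfrac12(1-\min m^z)=\eta^2/|\lambda|^2=1-\kappa^3,\qquad\kappa=k/k_\infty.$$

Equation (11) becomes $\kappa'=\frac43k_\infty^2(1-\kappa^3)$. To leading order in $\alpha$, the time and distance needed to go from $\kappa_0$ to $\kappa_1$ are

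$$t=\frac{3}{4\alpha k_\infty^2}\big[\Phi_+\big]_{\kappa_0}^{\kappa_1},\qquad\ell=\frac{3}{2\alpha k_\infty}\big[\Phi_-\big]_{\kappa_0}^{\kappa_1},\qquad\Phi_\pm=\frac16\ln\frac{1+\kappa+\kappa^2}{(1-\kappa)^2}\pm\frac1{\sqrt3}\arctan\frac{2\kappa+1}{\sqrt3}. \tag{13}$$

The 5% criterion of Ref. [3] corresponds to $\kappa_1^3=0.95$. A neutral soliton keeps its full polarization and only broadens, with $\eta^{-2}=\eta_0^{-2}+4s/3$.

*Conclusions.—* We have extended the soliton solution of the isotropic LLG equation from zero damping to times of order $1/\alpha$, for large data and both spin torques. The current controls chirality through Eq. (12), while Eq. (10) limits what it can do against damping. The theorem is a limit statement and gives no convergence rate in $\alpha$. It does not cover anisotropy, or bound states of solitons with equal velocities.

---

# Supplementary Materials

We write $\|\cdot\|$ for the $L^2$ norm, $M=\|q\|^2$ and $P=\int\operatorname{Im}\bar qq_x$. "NLS" means Eq. (3) with $\alpha=0$. Constants $C,c>0$ are independent of $\alpha$.

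## A. Exact mapping and a priori bounds

Choose a tangent frame $\mathbf e_1$, $\mathbf e_2=\mathbf e_1\times\mathbf m$ that is parallel along $x$. Identify a tangent vector $\mathbf v$ with $\mathbf v\cdot\mathbf e_1+i\mathbf v\cdot\mathbf e_2$. Then $-\mathbf m\times$ becomes multiplication by $i$, $\mathbf m_x$ becomes $q$, and $\mathbf m_t$ becomes $v=(\alpha+i)q_x-i\alpha wq$. Equality of mixed derivatives gives

$$q_t=v_x+iVq,\qquad V_x=\operatorname{Im}\bar qv.$$

The choice $V(-\infty)=0$ yields Eq. (3).

We need three bounds.

- The mass satisfies $dM/dt=2\alpha(wP-\|q_x\|^2)\le\alpha w^2M/2$.
- For $H=\|q_x\|^2-\frac14\int|q|^4$ we have $dH/dt=-2\alpha\operatorname{Re}\int(\bar q_{xx}+\frac12|q|^2\bar q)F$. Put $D=\|q_{xx}\|$, so that $\|q_x\|\le CD^{1/2}$ and $\|q\|_\infty\le CD^{1/4}$. One integration by parts in the nonlocal term gives $dH/dt\le\alpha[-2D^2+C(1+D^{3/2})]\le C\alpha$.
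- By Eq. (2), $L=\int(1-m^z)=\frac12\|\mathbf m-\mathbf e_z\|^2$ satisfies $dL/dt\le\alpha(M+|w|\sqrt{2LM})$.

Therefore

$$\|q\|_{H^1}+\|\mathbf m-\mathbf e_z\|\le C\qquad\text{for }0\le t\le(S+1)/\alpha. \tag{A.1}$$

With standard local parabolic theory, this also shows that the solution exists and stays smooth in $x$.

Let $q^\circ$ be the NLS solution that equals $q$ at a time $t_0\le S/\alpha$. It is bounded in $H^1$, and (A.1) gives $\frac d{dt}\|q-q^\circ\|^2\le C\|q-q^\circ\|^2+C\alpha$. With $T=\ln\ln(1/\alpha)$, it follows that

$$\sup_{t_0\le t\le t_0+T}\|q-q^\circ\|\to0\quad\text{uniformly in }t_0. \tag{A.2}$$

We call $[t_0,t_0+T]$ a window.

## B. Exact evolution of the scattering coefficient

Let $g$ be the right Jost solution:

$$\partial_xg_1=-i\lambda g_1+\tfrac12\bar qg_2,\qquad\partial_xg_2=-\tfrac12qg_1,\qquad g(+\infty)=(0,1).$$

Then $a=\det(f,g)$. From $\partial_x|f|^2=-2\eta|f_2|^2$ and $\partial_x|g|^2=2\eta|g_1|^2$ we obtain

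$$|a|\le|f|\le1,\qquad|g|\le1,\qquad\|f_2\|^2,\ \|g_1\|^2\le\frac1{2\eta}. \tag{B.1}$$

The Volterra equations show that $f,g\in L^\infty$ and $f_2,g_1\in L^2$ are analytic in $\lambda$. They are also Lipschitz in $q$ on bounded sets of $L^2$, locally uniformly in $\lambda$.

We have $a-1=\frac12\int\bar qf_2$ and $f_2=-\frac12\int_{-\infty}^xe^{i\lambda(x-x')}qf_1\,dx'$. Estimating $f_2$ directly, and after one integration by parts, gives on bounded sets of $H^1$

$$|a-1|\le\frac M{4\eta},\qquad|a-1|\le\frac{C(1+1/\eta)}{|\lambda|}. \tag{B.2}$$

The canonical factorization of bounded analytic functions [11] and the first bound give Eq. (5), with $\sum\eta_j+\mu(\mathbb R)<\infty$. The same holds for any locally uniform limit of such functions $a$.

The products $A=f_1g_1$, $B=f_2g_2$ and $Z=f_1g_2+f_2g_1$ satisfy

$$A_x=-i\lambda A+\tfrac12\bar qZ,\qquad B_x=i\lambda B-\tfrac12qZ,\qquad Z_x=\bar qB-qA.$$

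The variation of $a$ is $\delta a=\frac12\int(A\,\delta q+B\,\delta\bar q)$. Define

$$\sigma=\tfrac12(qA+\bar qB),\qquad\mathcal A=\int\sigma,\qquad\mathcal K=\int|q|^2(Z-a)=2\int|q|^2f_2g_1.$$

Integration by parts gives

$$\begin{aligned}
\delta q=-iq_x:&\quad\delta a=\lambda\mathcal A+\tfrac i2\textstyle\int|q|^2Z,\\
\delta q=q_{xx}:&\quad\delta a=-\lambda\left(\lambda\mathcal A+\tfrac i2\textstyle\int|q|^2Z\right)-\tfrac i2\textstyle\int Z\operatorname{Im}\bar qq_x,\\
\delta q=iVq,\ V\text{ real}:&\quad\delta a=\tfrac i2\textstyle\int V_x(Z-a).
\end{aligned}$$

Adding the contributions of $F$, we find that along Eq. (3)

$$\partial_sa=-\lambda(\lambda-w)\mathcal A-\tfrac i2\lambda\mathcal K-\tfrac i2\left[(\lambda-w)M+P\right]a. \tag{B.3}$$

The first variation above and (B.1) also give

$$|\mathcal A|+|\lambda\mathcal A|\le C\eta^{-1/2}\qquad(\eta\le1). \tag{B.4}$$

## C. Time averages along the NLS flow

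For a function of the form (5), put

$$\Theta(\lambda)=\frac i2\int\frac{d\mu(\xi)}{\xi-\lambda}+\sum_j\Theta_j,\qquad\Theta_j=-2i\eta_j\left(\frac1{\lambda-\lambda_j}+\frac1{\lambda-\bar\lambda_j}\right).$$

**Lemma 1.** *Let $q_n$ be smooth NLS solutions, bounded in $H^1$, whose coefficients $a_n$ converge locally uniformly to $a$. Let $\langle\cdot\rangle$ denote the average over $[0,T_n]$, where $T_n\to\infty$. Then:*

*(a) $\langle\mathcal A\rangle\to a\Theta$.*

*(b) $\limsup|\lambda\langle\mathcal K\rangle|\le C$, with $C$ depending only on the $H^1$ bound.*

*(c) If $a$ has no zeros, then $\langle\|q_n\|_\infty\rangle\to0$.*

*Proof.* The time part of the Lax pair is

$$f_t=-\lambda f_x+Wf,\qquad g_t=-\lambda g_x+Wg,\qquad W=-\frac i4\begin{pmatrix}|q|^2&2\bar q_x\\2q_x&-|q|^2\end{pmatrix}.$$

The matrix $W$ is traceless, anti-Hermitian and independent of $\lambda$. Set

$$h=\ln|f|^2,\qquad p=\frac{2\bar f_1f_2}{|f|^2},\qquad\zeta=\frac{|f_1|^2-|f_2|^2}{|f|^2},\qquad\nu=\det(\partial_\lambda f,g).$$

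Then $|p|^2+\zeta^2=1$, and direct differentiation gives

$$p_x=(ik-\eta\zeta)p-\zeta q,\qquad\zeta_x=\operatorname{Re}\bar qp+\eta|p|^2,\qquad h_x=-\eta(1-\zeta),\qquad\nu_x=-if_2g_1, \tag{C.1}$$

$$h_t+2kh_x=\eta\operatorname{Im}\bar qp,\qquad\nu_t+2\lambda\nu_x=-\sigma. \tag{C.2}$$

The last identity is an integrated microscopic conservation law of the kind used in Ref. [12]. Both $h$ and $\nu$ vanish at $-\infty$. At $+\infty$ they equal $\ln|a|^2$ and $\partial_\lambda a$.

(a) Let $U(\lambda)=\eta\int\operatorname{Im}\bar qp$. Integrating the equation for $\zeta$ gives $\eta\|p\|\le\|q\|$. The equation for $h$, with $|p|^2\le2(1-\zeta)$, gives $\eta\|p\|^2\le4\ln(1/|a|)$. Hence

$$|U|\le M,\qquad U^2\le4\eta M\ln(1/|a|). \tag{C.3}$$

Let $\partial_\lambda$ be the Wirtinger derivative. Expanding $\partial_\lambda f$ in the basis $f,g$ shows that

$$G:=\int\left(\partial_\lambda h-\frac\nu a\right)dx=\int\frac{\det(f,\partial_\lambda f)\,f^\dagger g}{a|f|^2}\,dx.$$

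Both factors in the numerator are bounded in $L^2$, by (B.1) and Cauchy's estimates. So $G$ is bounded, uniformly in $n$ and $t$, on compact sets where the limit $a$ does not vanish. By (C.2), for each solution,

$$\frac{dG}{dt}=\partial_\lambda U-\ln|a|^2+2i\eta\frac{\partial_\lambda a}a+\frac{\mathcal A}a.$$

Average this identity over $[0,T_n]$. Along a subsequence, $\langle U\rangle$ has a weak-$*$ limit $U_\infty$, and the analytic functions $\langle\mathcal A\rangle$ have a locally uniform limit $\mathcal A_\infty$. Away from the zeros of $a$,

$$\frac{\mathcal A_\infty}a=\ln|a|^2-2i\eta\frac{\partial_\lambda a}a-\partial_\lambda U_\infty. \tag{C.4}$$

The left side is analytic there. Applying $\partial_{\bar\lambda}$ gives

$$(\partial_k^2+\partial_\eta^2)U_\infty=4\,\partial_k\ln|a|^2.$$

By (C.3), $U_\infty$ is bounded. It tends to zero as $\eta\to0$ for almost every $k$, because $\ln|a|$ has finite boundary values almost everywhere [11].

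The same equation is solved by

$$U_*=\eta\int\frac{\xi-k}{|\xi-\lambda|^2}\,d\mu(\xi)+2\sum_j(k-k_j)\ln|b_j|^2.$$

We have $|b_j|^{-2}=1+4\eta\eta_j/|\lambda-\lambda_j|^2$. Use $\ln(1+r)\le\sqrt r$ for $\eta\le2\eta_j$ and $\ln(1+r)\le r$ otherwise. This bounds the $j$th term by $C\eta_j$. So $U_*$ is bounded, and it tends to zero as $\eta\to0$ by dominated convergence.

The difference $U_\infty-U_*$ is bounded and harmonic, with removable singularities at the zeros. Its boundary values vanish almost everywhere, so it is zero.

Insert $U_*$ in (C.4). The measure contributes $\frac i2\int d\mu/(\xi-\lambda)$, and each zero contributes $-2(\lambda-k_j)\partial_\lambda b_j/b_j=\Theta_j$. The limit does not depend on the subsequence, which proves (a).

(b) Combine (C.2) with $\partial_t|q|^2=-2\partial_x\operatorname{Im}\bar qq_x$, as in interaction virial identities [13]:

$$i\lambda\mathcal K=\frac d{dt}\int|q|^2\nu-2\int\nu_x\operatorname{Im}\bar qq_x+\int|q|^2\sigma.$$

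By (B.1), $|\nu|\le1/(2\eta)$, $|\nu_x|\le1$ and $|\sigma|\le|q|$. The first term averages to zero. The other two are bounded independently of $\lambda$.

(c) Take $\lambda=iy$ with $y$ large. The ratio $r=f_2/f_1$ satisfies

$$r=-\tfrac12(\partial_x+y)^{-1}(q+\bar qr^2),\qquad\ln a=\tfrac12\int\bar qr.$$

Multiply both $q$ and $\bar q$ by a complex number $z$ with $|z|\le2$, and iterate in the algebra $H^1$. The operator $(\partial_x+y)^{-1}$ has norm at most $1/y$ on $H^1$. It equals $1/y+O(y^{-2})$ as a map from $H^1$ to $L^2$. Thus, uniformly on bounded sets of $H^1$,

$$\ln a=z^2a_2-\frac{z^4}{16y^3}\int|q|^4+O(y^{-4}),\qquad a_2=-\frac M{4y}+O(y^{-2}), \tag{C.5}$$

where $a_2$ is independent of $z$. Since $\mathcal A/a=\partial_z\ln a$ at $z=1$, Cauchy's estimate gives

$$\frac{\mathcal A}a-2\ln a=-\frac1{8y^3}\int|q|^4+O(y^{-4}).$$

If the limit $a$ has no zeros, then $\Theta=2\ln a$. Part (a) then gives $\limsup\langle\int|q_n|^4\rangle\le C/y$ for every large $y$. The bound $\|q\|_\infty^3\le C\|q_x\|(\int|q|^4)^{1/2}$ finishes the proof. ∎

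## D. Darboux transformation and resolution into solitons

At a zero $\lambda_j$ we have $f=\gamma_je^{i\lambda_jx}g$. Define the centre $X_j$ by $|\gamma_j|=e^{\eta_jX_j}$, so that

$$|f|=e^{-\eta_j(x-X_j)}|g|.$$

Under NLS, $d\gamma_j/dt=-i\lambda_j^2\gamma_j$, and hence $dX_j/dt=2k_j$.

Suppose that $\lambda_j$ lies in a fixed compact set and that $|\partial_\lambda a(\lambda_j)|\ge c$. Put $\epsilon_0=|f(X_j)|=|g(X_j)|$. Since $|f|$ decreases and $|g|$ increases,

$$c\le\int|f||g|\le\int\min\left(\epsilon_0,e^{-\eta_j|x-X_j|}\right)dx.$$

So $\epsilon_0$ is bounded below. This has two consequences.

First, evaluating $|f|/|g|$ at the point $X_j$ for two nearby fields shows that $X_j$ is uniformly continuous in $q\in L^2$.

Second, $\partial_x\ln|f|^2=-\eta_j(1-\zeta)$ and $\partial_x\ln|g|^2=\eta_j(1+\zeta)$ give

$$\int_{-\infty}^{X_j}(1-\zeta)\,dx+\int_{X_j}^\infty(1+\zeta)\,dx\le C. \tag{D.1}$$

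We now use the standard Darboux removal of a soliton (see Ref. [14]). With $f$ and $p$ evaluated at $\lambda_j$, the matrix

$$1-\frac{2i\eta_j}{\lambda-\bar\lambda_j}\frac{ff^\dagger}{|f|^2}$$

maps the Lax pair of $q$ to that of the NLS solution $\tilde q=q+2\eta_jp$. After division by $b_j$ it maps both Jost solutions to the new ones. Hence $\tilde a=a/b_j$, and the other centres are unchanged. By (C.1), $\tilde q$ is bounded in $H^1$ and

$$p_x=(ik_j+\eta_j\zeta)p-\zeta\tilde q,\qquad\zeta_x=\operatorname{Re}\bar{\tilde q}p-\eta_j|p|^2. \tag{D.2}$$

Integrating the first equation outward from $X_j$ and using (D.1) gives

$$|p(x)|\le Ce^{-\eta_j|x-X_j|}+C\int e^{-\eta_j|x-x'|}|\tilde q(x')|\,dx'. \tag{D.3}$$

**Lemma 2.** *In Lemma 1, suppose that $a$ has exactly $N$ zeros, all simple. Suppose also that the corresponding centres of $q_n$ satisfy $|X_i-X_j|\to\infty$ for $i\neq j$, uniformly on $[0,T_n]$. Then, outside a vanishing fraction of $[0,T_n]$, $q_n$ is uniformly $o(1)$-close to a sum of $N$ solitons with parameters $\lambda_j$, located within $O(1)$ of the $X_j$. Moreover,*

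$$\langle\mathcal K\rangle\to-\frac{32}3\,a\sum_j\frac{\eta_j^3}{(\lambda-\lambda_j)(\lambda-\bar\lambda_j)}. \tag{D.4}$$

*Proof.* Remove the $N$ zeros one at a time. The final field has a zero-free limiting coefficient. By Lemma 1(c), it is uniformly $o(1)$ outside a vanishing fraction of times. This holds for each of the finitely many orders of removal.

Take any sequence of the remaining times. By induction using (D.3), each intermediate field, and $q_n$ itself, is bounded by

$$o(1)+C\sum_ie^{-c|x-X_i|},$$

where the sum runs over the zeros not yet removed.

Now remove $\lambda_j$ first. The resulting $\tilde q$ tends to zero on bounded neighborhoods of $X_j$. Every local limit of (D.2) therefore satisfies $\zeta_x=-\eta_j(1-\zeta^2)$. By (D.1), it is $\zeta=-\tanh\eta_j(x-x_j)$ with $x_j-X_j$ bounded. So $q_n=\tilde q-2\eta_jp$ approaches a soliton near $X_j$. Together with the pointwise bound, this proves the first claim.

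For (D.4), fix $\lambda$ with $a(\lambda)\neq0$. Far from all centres, the Volterra equations show that $f_2g_1$ is uniformly small. That region contributes arbitrarily little to $\mathcal K$.

Near $X_j$, the local limits of $f$ and $g$ are bounded solutions of the one-soliton problems. They are therefore multiples of

$$\left(\lambda-k_j-i\eta_j\tanh\eta_j(x-x_j),\ \frac q{2i}\right),\qquad\left(\frac{\bar q}{2i},\ \lambda-k_j+i\eta_j\tanh\eta_j(x-x_j)\right),$$

where $q$ now denotes that soliton. The multiples are nonzero because $\det(f,g)=a$. They cancel in the ratio

$$\frac{f_2g_1}a=-\frac{|q|^2}{4(\lambda-\lambda_j)(\lambda-\bar\lambda_j)}.$$

Since $\int|q|^4=64\eta_j^3/3$ and $|\mathcal K|\le2M$, Eq. (D.4) follows. ∎

## E. Proof of the theorem

**Step 1: the limiting equation.** By (A.1) and (B.3), $a$ is Lipschitz in $s$, uniformly in $\alpha$ and locally uniformly in $\lambda$. From any sequence $\alpha\to0$, extract a subsequence along which $a$ converges. From now on $a(\lambda,s)$ denotes the limit. By (B.2), the convergence is uniform on $\eta\ge\delta$, and $a\to1$ there as $|\lambda|\to\infty$, uniformly in $s$.

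Integrate (B.3) in $s$. Replacing $\mathcal A$ and $\mathcal K$ by their window averages costs $o(1)$, because $\alpha T\to0$ and translation is continuous on $w$ in $L^1_{\rm loc}$. By (A.2), these averages may be computed along NLS solutions. Lemma 1 and dominated convergence give, for each $\lambda$ and almost every $s$,

$$\partial_sa=-\lambda(\lambda-w)a\Theta-\tfrac i2\lambda\mathcal K_\infty-\tfrac i2\left[(\lambda-w)M_\infty+P_\infty\right]a,\qquad|\lambda\mathcal K_\infty|\le C. \tag{E.1}$$

The subscript $\infty$ denotes weak-$*$ limits in $s$. The functions $M_\infty\ge0$ and $P_\infty$ are real and bounded.

Let $s_0$ be the largest time such that $a$ has the asserted form on $[0,s_0]$. Suppose that $s_0<S$. We show that this form persists on an interval $J=[s_0,s_0+\tau]$ with $\tau>0$.

**Step 2: no soliton is created.** Solutions of Eq. (7) remain distinct and stay in the upper half-plane. By Eq. (8), $\mu_{s_0}$ has a bounded density. So there are $\delta_0\in(0,1]$ and $c_0>0$ with

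$$\eta_j(s_0)\ge4\delta_0,\qquad|a(\lambda,s_0)|\ge c_0\quad\text{for }0<\eta\le\delta_0.$$

For small $\tau$, the $N$ zeros continue through $J$, remain simple, and stay above $2\delta_0$. Call them the old zeros.

Fix $\delta\le\delta_0$. As long as $a$ does not vanish on the line $\eta=\delta$, the argument principle shows that the old zeros are the only ones above it. On this line, (E.1) gives

$$\partial_s|a|^2=-2|a|^2(k^2-wk-\eta^2)\operatorname{Re}\Theta+2\eta(2k-w)|a|^2\operatorname{Im}\Theta-\operatorname{Re}(i\lambda\mathcal K_\infty\bar a)+\eta M_\infty|a|^2. \tag{E.2}$$

The second term is bounded by (B.4) and Lemma 1(a). The third is bounded by (E.1), and the fourth is nonnegative.

For the first term we use

$$\operatorname{Re}\Theta_j=-2\eta_j\left[\frac{\eta-\eta_j}{|\lambda-\lambda_j|^2}+\frac{\eta+\eta_j}{|\lambda-\bar\lambda_j|^2}\right].$$

For an old zero this is $O((1+k^2)^{-1})$, so its contribution to (E.2) is bounded.

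Any other zero has $\eta_j<\eta$, and therefore

$$0\le-\operatorname{Re}\Theta_j\le|b_j|^{-2}-1.$$

Let $a_\mu$ be the exponential factor in Eq. (5). Its contribution to $-\operatorname{Re}\Theta$ is $\ln|a_\mu|^{-2}$, which lies between $0$ and $|a_\mu|^{-2}-1$. Let $\Theta_{\rm rest}$ be $\Theta$ with the old zeros omitted. The inequality $\sum r_i\le\prod(1+r_i)-1$ for $r_i\ge0$ gives

$$0\le-|a|^2\operatorname{Re}\Theta_{\rm rest}\le1.$$

Since $k^2-wk-\eta^2\ge-w^2/4-1$, the first term of (E.2) is bounded below.

We conclude that $\partial_s|a|^2\ge-C$, **with $C$ independent of $k$ and $\delta$**. Choose $\tau<c_0^2/(2C)$. Then $|a|^2\ge c_0^2/2$ on the line up to the first time a zero touches it, so no such time exists in $J$. As $\delta$ is arbitrary, $a$ has exactly $N$ zeros throughout $J$.

**Step 3: the centres separate.** Use (A.2), the uniform continuity of $X_j$, and the NLS law $dX_j/dt=2k_j$. Along the LLG solution, $X_j$ increases by $2k_j+o(1)$ in each unit of time, uniformly. Summing gives

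$$\alpha X_j(s/\alpha)\to2\int_0^sk_j\,ds'\quad\text{uniformly on }[0,s_0+\tau],$$

where $k_j$ refers to the zeros of the limit $a$.

By (H2) at $s_0$ and continuity, we may shrink $\tau$ so that these limiting world lines have no tangency on $J$. They then meet at only finitely many $s$. For every other $s\in J$, the centres are at distance of order $1/\alpha$ throughout the window starting at $s/\alpha$. Lemma 2 applies, so $\mathcal K_\infty$ is given by (D.4).

**Step 4: identification.** On $J$, Eq. (E.1) now reads

$$\frac{\partial_sa}a=-\lambda(\lambda-w)\Theta+\frac{16i}3\lambda\sum_j\frac{\eta_j^3}{(\lambda-\lambda_j)(\lambda-\bar\lambda_j)}-\frac i2\left[(\lambda-w)M_\infty+P_\infty\right]. \tag{E.3}$$

The residues at $\lambda_j$ give

$$-\frac{d\lambda_j}{ds}=2i\eta_j\lambda_j(\lambda_j-w)+\frac83\eta_j^2\lambda_j,$$

which is Eq. (7).

Next integrate (E.3) in $s$, take the real part, and let $\eta\to0$ against a test function of $k$. Every term not containing $\mu$ is purely imaginary on the real axis, while $\ln|a_\mu|\to-\frac\pi4\mu$. We obtain

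$$\partial_s\mu=-2(\xi^2-w\xi)\mu,$$

whose solution is Eq. (8).

This contradicts the choice of $s_0$, so $s_0=S$. The limit is independent of the subsequence, which proves the convergence of $a$. The energy formula follows by comparing Eq. (5) with the uniform expansion $\ln a(iy)=-M/(4y)+O(y^{-2})$ from (C.5). This proves (i).

**Step 5: the magnetization.** By (H2) and Step 3, Lemma 2 applies on the window starting at $s/\alpha$ for all but finitely many $s\in[0,S]$. By (A.2) and the $H^1$ bounds, its conclusion passes from $q^\circ$ to $q$. Integrating over $s$ shows that the exceptional times have total length $o(1/\alpha)$.

Along any sequence of the other times, each local limit of spatial translates of $q$ is either zero or one of the $N$ solitons. The field $q$ determines $\mathbf m$ up to a rigid rotation. The corresponding limit of $\mathbf m$ is therefore a constant or a rotated profile (6).

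By (A.1), this limit differs from $\mathbf e_z$ by a square integrable function. So the constant is $\mathbf e_z$, and the rotation fixes $\mathbf e_z$ and only changes the phase $\theta$. Since the translations were arbitrary, the approximation is uniform in $x$. Step 3 supplies the positions, and (ii) follows. ∎
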